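\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{I}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Kk}{\mathfrak{K}}
\newcommand{\Mm}{\mathsf{M}}
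\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{\llbracket #1\rrbracket}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title{Renormalised functional central limit theorems for rough volatility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an invariance principle for nonlinear stochastic Volterra equations with kernel $t^{H-1/2}$, for every $H\in(0,\frac12)$. The driving noise is any stationary, rapidly mixing process with finite moments, in discrete or continuous time. The approximations converge to the It\^o solution once $\fl{1/(2H)}$ local counterterms, of sizes $n^{1/2-rH}$, are subtracted. These counterterms are forced: if a divergent one is altered, the system follows a deterministic fractional differential equation on a shorter time scale. The theorem covers the rough Bergomi, rough Heston and quadratic rough Heston models. It extends the Wong--Zakai theorem for nonlinear rough Volterra equations from $H>\frac14$ to all $H>0$. It also shows that the plain rough Donsker scheme is valid for all $\ell$-wise independent innovations in our class if and only if $\ell H>\frac12$. The proof is a multiscale martingale approximation and uses neither rough paths nor regularity structures.
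\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Diffusions are credible models because they do not depend on the fine structure of the noise. Donsker's theorem expresses this for random walks. Wong and Zakai~\cite{WZ65}, Khasminskii~\cite{Kha66}, Papanicolaou and Kohler~\cite{PK74} and Kelly and Melbourne~\cite{KM16} extended it to differential equations driven by smooth, mixing or chaotic signals. In all these results the microscopic noise leaves only two traces in the limit, a covariance matrix and a finite drift. Rough volatility~\cite{BFG16,ER19,GJR18} replaces diffusions by Volterra equations with kernel $t^{H-1/2}$, where $H$ is of the order of $0.1$. It is natural to ask whether these equations are universal in the same way.

Two partial answers are available. Horvath, Jacquier, Muguruza and S{\o}jmark~\cite{HJMS} proved a rough Donsker theorem for iid innovations, when the variance is a function of a fractional integral of a diffusion. Richard, Tan and Yang~\cite{RTY23} proved convergence of the Euler scheme for the rough Heston model, in which the variance solves a nonlinear equation. Both arguments need the innovations to be martingale differences, and some such condition is necessary. If the volatility has a covariance of order $n^{-H}$ with the next innovation, then after $n$ steps of size $n^{-1/2}$ the log-price has drifted by $n^{1/2-H}$.

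The second answer is due to Bayer, Friz, Gassiat, Martin and Stemper~\cite{BFGMS}, who removed this divergence by renormalisation when the noise is a smoothed Brownian motion. Their Wong--Zakai theorem, modelled on that of Hairer and Pardoux~\cite{HP15}, holds for all $H$ if the volatility is an explicit function of fractional Brownian motion. For nonlinear Volterra equations it is proved for $H>\frac14$, and Bonesini, Ferrucci, Gasteratos and Jacquier~\cite{BFGJ} record that no complete proof is available below this value. The recent theorem of Lee, Jang and Park~\cite{LJP26} concerns kernels without singularity. For non-Gaussian noise, the closest result we know is that of Chandra and Shen~\cite{CS17} on the stochastic heat equation, where higher cumulants enter the renormalisation. The general theory of singular SPDEs~\cite{BCCH21,BHZ19,CH16} produces renormalised limits for noises that are stationary in continuous time and obey cumulant bounds, and~\cite{BFG20} explains how to bring Volterra equations within its scope. Identifying such limits with It\^o solutions is a separate problem, as is the treatment of discrete recursions.

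We give an answer for every $H\in(0,\frac12)$, for nonlinear systems, and for general rapidly mixing noise in discrete or continuous time. There are functions $c_1,c_2,\ldots$, each a polynomial in the derivatives of the diffusion coefficient, such that the approximations converge to the It\^o solution after the drift
$$
\sum_{1\le r\le 1/(2H)} n^{1/2-rH}c_r(Y)
$$
is subtracted (Theorem~\ref{thm:Main}). We also find the limit when the $c_r$ are omitted or replaced by other functions (Theorem~\ref{thm:Class}). In particular, a finite correction of It\^o--Stratonovich type arises only when $1/(2H)$ is an integer. We give no rates of convergence, and we have not tried to minimise the moment and mixing assumptions.

The proof starts from Gordin's martingale approximation~\cite{Gor69} and the perturbed test functions of~\cite{PSV77}. We apply them to the forward curve, which restores the Markov structure as in~\cite{VZ19}. The counterterms are fixed by an induction on the order with a boundary condition at large scales, an idea due to Polchinski~\cite{Pol84}; see~\cite{Duc21,Kup16} for renormalisation group methods in SPDEs. The new ingredient is the explicit recursion~\eqref{eq:Flow}, which doubles the time scale of the corrector and handles all orders at once, with no trees or diagrams.

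Section~\ref{sec:Results} presents the models and the main theorems, which are proved in Section~\ref{sec:Proof}. Section~\ref{sec:Appl} applies them to Wong--Zakai approximations and to the rough Donsker scheme. The mixing estimates are proved in the appendix.

\vspace{0.3cm}
\textbf{Notations}:
We write $\TT:=[0,1]$, $\Dd(\TT)$ for the Skorokhod space and $\Cc^\gamma(\TT)$ for the H\"older space, with seminorm $[\cdot]_\gamma$. The norm of $L^p(\Omega)$ is $\|\cdot\|_{p}$. The coefficient of $\eps^r$ in a formal power series $G$ is $G^{(r)}$. Throughout, $H\in(0,\frac12)$ is fixed.

\section{Weak convergence of nonlinear rough volatility models}\label{sec:Results}

\subsection{Volterra systems and their noise}
Let $W$ be a Brownian motion in $\RR^{d'}$ with covariance matrix~$\Gamma$. We approximate the $\RR^d$-valued system
\begin{equation}\label{eq:System}
Z_t=\int_0^t b(Y_s)\D s+\int_0^t\sigma(Y_s)\D W_s,\qquad
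Y_t=y(t)+\int_0^t(t-s)^{H-1/2}\D Z_s,\qquad t\in\TT.
\end{equation}
Solutions are continuous weak solutions in the It\^o sense. In applications the log-price is a coordinate of~$Z$. For $\gamma\in(\frac12-H,\frac12)$, the operator
\begin{equation}\label{eq:G}
(\Gg z)(t):=\Big(\frac12-H\Big)\int_0^\infty\big(z(t)-z((t-x)^+)\big)x^{H-3/2}\D x
\end{equation}
is bounded from $\Cc^\gamma(\TT)$ to $\Cc^{\gamma+H-1/2}(\TT)$, because the bracket changes by at most $2[z]_\gamma(x\wedge|t-t'|)^\gamma$ when $t$ is replaced by~$t'$. Integrating by parts on $[0,t-\delta]$ and letting $\delta\downarrow0$ shows that the second equation in~\eqref{eq:System} reads $Y=y+\Gg Z$. This pathwise description is the one used in~\cite{HJMS}.

\begin{assumption}\label{assu:Model}
The curve $y$ is continuous on $\TT$ and $\Cc^1$ on $(0,1]$, with $|y'(t)|\le Ct^{H-1}$. The coefficients $b$ and $\sigma$ are continuous. For some $I\subset\{1,\ldots,d\}$, they depend only on the coordinates in $I$, and their rows indexed by $I$ have linear growth. The law of $(Y,Z)$ in~\eqref{eq:System} is unique.
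\end{assumption}

The noise lives on a standard Borel probability space with an invertible, ergodic, measure preserving map $\tau$ and an increasing family of $\sigma$-fields $\Ff_j=\tau^{-j}\Ff_0$, $j\in\mathbb{Z}$. It is a right-continuous process $(\xi(s))_{s\in\RR}$ in $\RR^{d'}$ such that $\xi(s+1)=\xi(s)\circ\tau$, and $\xi(s)$ is $\Ff_0$-measurable for $s<0$. A stationary sequence $(\xi_j)$ is identified with the process $\xi(s)=\xi_{\fl{s}+1}$. A \emph{monomial} of degree $i\ge0$ is a product of coordinates $\xi^{a_1}(s_1)\cdots\xi^{a_i}(s_i)$, and $s_1,\ldots,s_i$ are its \emph{times}.

\begin{assumption}\label{assu:Noise}
The noise is centred, and $\sup_{0\le s<1}|\xi(s)|$ has finite moments of all orders. For every $p\ge1$ there is $C_p$ such that
$$
\|\EE[\Mm|\Ff_0]-\EE[\Mm]\|_p\le C_p\,t^{-p}
$$
for all $t\ge1$ and all monomials $\Mm$ of degree at most $p$ with times in $[t,\infty)$.
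\end{assumption}

Following Gordin~\cite{Gor69}, set
\begin{equation}\label{eq:Gordin}
\chi_j:=\int_j^\infty\EE[\xi(s)|\Ff_j]\D s,\qquad
m_j:=\int_{j-1}^j\xi(s)\D s+\chi_j-\chi_{j-1},\qquad
W_n(t):=\frac1{\sqrt n}\sum_{j=1}^{\fl{nt}}m_j.
\end{equation}
The $m_j$ are stationary ergodic martingale differences with all moments finite. By the martingale invariance principle~\cite[Theorem~23.1]{Bil68}, $W_n$ converges weakly to a Brownian motion with covariance $\Gamma:=\EE[m_1m_1^\top]$, and this is the matrix used in~\eqref{eq:System}. Moreover $W_n-\sqrt n\int_0^\cdot\xi(ns)\D s$ tends to zero uniformly on $\TT$, in probability.

\subsection{Examples}

\begin{example}\label{ex:Noise}
Given the moment condition, the last part of Assumption~\ref{assu:Noise} holds if the strong mixing coefficients of $\xi$ decay faster than any power, by~\cite[Lemma~2.1]{McL75}. It also holds if $\xi_j$ is a function of iid variables $\alpha_j,\alpha_{j-1},\ldots$ and $\|\xi_0-\EE[\xi_0|\alpha_0,\ldots,\alpha_{-t}]\|_p$ decays faster than any power of $t$, for each~$p$. Indeed, by H\"older's inequality, $\Mm$ is then close to a variable independent of~$\Ff_0$. This includes functions of geometrically ergodic Markov chains, ARMA processes and mollified white noise.
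\end{example}

\begin{example}\label{ex:Bergomi}
Let $d=d'=2$, let $\Gamma$ be a correlation matrix with off-diagonal entry $\rho$, and put $\sigma(x)=\mathrm{diag}(1,f(x^1))$ and $b(x)=(0,-\frac12f(x^1)^2)$. Then $f(Y^1)$ is the volatility, $Z^2$ is the log-price and $Y^2$ plays no role. The rough Bergomi model~\cite{BFG16} is the case $f(x)=\sqrt{v_0}\,\mathrm{e}^{ax/2}$, $y^1(t)=-at^{2H}/(4H)$, with $a,v_0>0$. Assumption~\ref{assu:Model} holds with $I=\{1\}$. It still holds if $Y^1$ has Lipschitz coefficients, as in the quadratic rough Heston model~\cite{GJR20}.
\end{example}

\begin{example}
The rough Heston model~\cite{ER19} is given by $y=(v_0,0)$, $\sigma(x)=\sqrt{v}\,\mathrm{diag}(a,1)$ and $b(x)=(\mu(\bar v-v),-v/2)$, where $v=(x^1)^+$ and the parameters are positive. Uniqueness in law holds among solutions with $V:=Y^1\ge0$~\cite[Theorem~7.1]{ALP19}, and there are no others. Indeed, $Z^1$ is a positive multiple of the convolution of $V-v_0$ with $t^{-H-1/2}$. Near a time $t$ where $V$ attained a negative minimum, $Z^1$ would be affine with slope $\mu\bar v$ and $V$ would be smooth. Differentiating the convolution, this slope would be a positive multiple of
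$$
(V_t-v_0)t^{-H-1/2}+\Big(H+\frac12\Big)\int_0^t(V_t-V_{t-x})x^{-H-3/2}\D x<0,
$$
a contradiction.
\end{example}

\subsection{The renormalised scheme}
We treat two kinds of microscopic kernels $k$ and initial curves $y_n$ together.
\begin{enumerate}
\item[(C)] Continuous time: $k(t,s)=(t-s)^{H-1/2}\one_{\{s<t\}}$ and $y_n=y$.
\item[(D)] Discrete time: $\xi$ is a sequence, $y_n(t)=y(\fl{nt}/n)$ and $k(t,s)=w_{\fl t-\fl s}$. Here $w_i=0$ for $i\le0$, $w_i/i^{H-1/2}\to1$, and for $i\ge1$
$$
|w_{i+1}-w_i|\le Ci^{H-3/2},\qquad |w_{i+2}-2w_{i+1}+w_i|\le Ci^{H-5/2}.
$$
\end{enumerate}
The left-point, cell-average and moment-matching weights of~\cite{HJMS} all satisfy~(D).

The counterterms are defined by a centring condition. Let $\sigma,c_1,c_2,\ldots$ be smooth and $x\in\RR^d$. The equation
\begin{equation}\label{eq:Formal}
X(t)=x+\eps\int_0^tk(t,s)u(s)\D s,\qquad
u(t)=\sigma(X(t))\xi(t)-\sum_{r\ge1}\eps^rc_r(X(t))
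\end{equation}
has a unique solution in formal power series of $\eps$, obtained by Taylor expansion at~$x$. The sum $u^{(r)}(t)+c_r(x)$ involves only $\sigma$ and $c_1,\ldots,c_{r-1}$.

\begin{proposition}\label{prop:Counter}
Under Assumption~\ref{assu:Noise}, for every smooth $\sigma$ there are unique smooth functions $c_r=c_r[\sigma]$, $1\le r<1/H$, such that, for every $x$ and as $T\uparrow\infty$ through the integers,
\begin{equation}\label{eq:Centring}
\frac1T\int_0^T\EE\big[u^{(r)}(t)\big]\D t\longrightarrow0,\qquad 1\le r<1/H.
\end{equation}
Each $c_r(x)$ is a homogeneous polynomial of degree $r+1$ in $\sigma(x),\DD\sigma(x),\ldots,\DD^r\sigma(x)$, whose coefficients depend only on $k$ and on the law of~$\xi$.
\end{proposition}

For instance, if $\sigma_1,\ldots,\sigma_{d'}$ are the columns of $\sigma$, then
\begin{equation}\label{eq:c1}
c_1=\sum_{a,a'}(\DD\sigma_a)\sigma_{a'}\int_0^1\int_{-\infty}^tk(t,s)\EE[\xi^a(t)\xi^{a'}(s)]\D s\,\D t.
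\end{equation}

Choose locally Lipschitz $b_n$ and smooth $\sigma_n$ that converge locally uniformly to $b$ and $\sigma$, such that each derivative of $\sigma_n$ is at most $n^{o(1)}$ on each compact set. Mollification at scale $1/\log n$ always works, and no approximation is needed if $b$ and $\sigma$ already have this regularity. The scheme is
\begin{equation}\label{eq:Scheme}
\begin{aligned}
\dot Z_n(t)&=b_n(Y_n(t))+\sqrt n\,\sigma_n(Y_n(t))\xi(nt)-\sum_{1\le r\le1/(2H)}n^{1/2-rH}c_r[\sigma_n](Y_n(t)),\\
Y_n(t)&=y_n(t)+n^{1/2-H}\int_0^tk(nt,ns)\D Z_n(s),\qquad Z_n(0)=0.
\end{aligned}
\end{equation}
In case (D) this is an explicit Euler recursion on the grid of mesh~$1/n$. In case (C) it is a random fractional differential equation, which has a unique solution up to explosion. We set $(Y_n,Z_n)=0$ if explosion occurs on~$\TT$.

\begin{theorem}\label{thm:Main}
Let Assumptions~\ref{assu:Model} and~\ref{assu:Noise} hold. In both cases \textup{(C)} and \textup{(D)}, the probability of explosion tends to zero, and $(Y_n,Z_n)$ converges weakly to the It\^o solution $(Y,Z)$ of~\eqref{eq:System} in $\Dd(\TT)\times\Cc^\gamma(\TT)$, for every $\gamma<\frac12$.
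\end{theorem}

The next result describes what happens with any other counterterms~$a_r$. The choice $a_r=0$ gives a version of Khasminskii's theorem for fractional equations.

\begin{theorem}\label{thm:Class}
Let Assumption~\ref{assu:Noise} hold, let $\sigma$ and $a_r$ be bounded with bounded derivatives of all orders, and let
$$
X^\eps(t)=x+\eps\int_0^tk(t,s)\Big(\sigma(X^\eps(s))\xi(s)-\sum_{1\le r\le1/(2H)}\eps^ra_r(X^\eps(s))\Big)\D s.
$$
As $\eps\downarrow0$, the following alternative holds.
\begin{enumerate}[\upshape(i)]
\item Suppose $a_r=c_r$ for all $r<1/(2H)$. Then $X^\eps(\eps^{-1/H}\cdot)$ converges weakly in $\Dd(\TT)$ to the solution $Y$ of~\eqref{eq:System} with $y\equiv x$. The drift is $b=c_{1/(2H)}-a_{1/(2H)}$ if $1/(2H)$ is an integer, and $b=0$ otherwise.
\item Otherwise let $r<1/(2H)$ be the first index with $a_r\ne c_r$. Then $X^\eps(\eps^{-(r+1)/(H+1/2)}\cdot)$ converges uniformly on $\TT$, in probability, to the deterministic solution of
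$$
Y_t=x+\int_0^t(t-s)^{H-1/2}(c_r-a_r)(Y_s)\D s.
$$
If $a_r(x)\ne c_r(x)$, then $X^\eps(\eps^{-1/H}\cdot)$ is not tight in $\Dd(\TT)$.
\end{enumerate}
\end{theorem}

\section{A multiscale martingale approximation}\label{sec:Proof}

We work in microscopic time, where the noise has unit correlation length, the horizon is $n$ and the coupling is $\eps=n^{-H}$. The aim is to write each increment of $\int u$ as a martingale difference, plus a telescoping term, plus a remainder much smaller than $n^{-1/2}$. Decomposition~\eqref{eq:Gordin} alone leaves a remainder of order $\eps$, which is too large. We improve it one dyadic time scale at a time, so that at scale $N$ the remainder is of order~$1/N$. This is done for formal series in Sections~\ref{sec:Obs} and~\ref{sec:Corrector}, and transferred to the scheme in Section~\ref{sec:Decomp}.

\subsection{Forward curves}
Let $\Hh$ be the Banach space of curves $\theta:[0,\infty)\to\RR^d$ that are uniformly continuous on each $[j,j+1)$ and satisfy
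$$
\|\theta\|:=\sup_{t\ge0}|\theta(t)|+\sup_{0\le t\le t'\le t+1}(1+t)|\theta(t')-\theta(t)|<\infty.
$$
We use the same norm for scalar curves, and identify points of $\RR^d$ with constant curves. The shift $S\theta:=\theta(\cdot+1)$ is a contraction of~$\Hh$. For $s<1$ put $\kappa_s:=k(1+\cdot,s)$, so that $S\kappa_s=\kappa_{s-1}$. The bounds on the first two derivatives of $t^{H-1/2}$, or on the first two differences of $w$, give
\begin{equation}\label{eq:Kernel}
\begin{aligned}
\|\kappa_s\|&\le C(1-s)^{H-1/2},&&s<1,\\
\|\kappa_s-\kappa_{s'}\|+\sup_{|t-t'|\le1}|\kappa_s(t)-\kappa_s(t')|&\le C(1-s)^{H-3/2},&&s-1\le s'\le s\le0.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:Abel}
Let $u$ be locally bounded on $[0,\infty)$ and zero on $(-\infty,0)$. Put $U_j:=\int_{j-1}^ju(s)\D s$ and $u_j^*:=\sup_{[j-1,j)}|u|$. For every integer $j\ge0$,
$$
\Big\|\int_0^jk(j+\cdot,s)u(s)\D s-\sum_{l\ge1}(\kappa_{1-l}-\kappa_{-l})(U_{j-l+1}+\cdots+U_j)\Big\|\le C\sum_{l\ge1}l^{H-3/2}u^*_{j-l+1}.
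$$
\end{lemma}
\begin{proof}
The integral equals $\sum_{l\ge0}\int_0^1\kappa_{s-l}\,u(j-l-1+s)\D s$. By~\eqref{eq:Kernel}, replacing $\kappa_{s-l}$ by $\kappa_{-l}$ produces the stated error. Summation by parts in $\sum_{l\ge0}\kappa_{-l}U_{j-l}$ gives the series.
\end{proof}

\subsection{Observables and the one-step operator}\label{sec:Obs}
Fix a radius $K>1$. For a smooth map $g$ from $\Hh$ to a finite-dimensional space, let $|g|_p:=\max_{i\le p}\sup_{\|\theta\|\le K}\|\DD^ig(\theta)\|$. We say that $g$ has \emph{range} $T$ if it depends only on the restriction of $\theta$ to $[0,T]$. These restrictions form a separable space. For an $\Ff_0$-measurable random smooth map $G$ of finite range, set
$$
\nn{G}_p:=\big\||G|_p\big\|_p+\sup\,(1+t)^p\Big\|\,\big|\EE[\Mm G|\Ff_{-j-t}]-\EE[\Mm G]\big|_p\Big\|_p.
$$
The supremum is over integers $j,t\ge0$ and monomials $\Mm$ of degree at most $p$ with times in $[-j,0)$. Conditional expectations are computed with regular conditional probabilities, hence for all $\theta$ at once. We call $G$ an \emph{observable} if these norms are finite for all $p$ and~$K$. Its \emph{local part} $\overline G$ is the restriction of $\EE[G]$ to constant curves, a function on~$\RR^d$.

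We write $\nn{G}\lesssim a$ if $\nn{G}_p\le C_pa$ for every $p$, and likewise for~$|g|$. A norm on the right-hand side may carry a larger index than~$p$. Constants may depend on $K$ and on orders of expansion, but never on time variables or scales.

\begin{lemma}\label{lem:Noise}
Let $G$ be an observable.
\begin{enumerate}[\upshape(i)]
\item If $g$ is deterministic, then $\nn{g}\lesssim|g|$.
\item Let $\Lambda$ be a linear operation built from differentiation, composition with linear contractions of $\Hh$ and multiplication by deterministic maps. If $|\Lambda g|\lesssim a|g|$ for deterministic $g$, then $\nn{\Lambda G}\lesssim a\nn{G}$.
\item For monomials $\Mm$ of a given degree with times in $[0,1)$, $\nn{\EE[\Mm\,(G\circ\tau)|\Ff_0]}\lesssim\nn{G}$.
\item For integers $l\ge0$, $\nn{\EE[G\circ\tau^l|\Ff_0]-\EE[G]}\lesssim(1+l)^{-2}\nn{G}$.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app:Noise}. Without coupling, one unit of time shifts both the curve and the noise, and acts on observables through
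$$
(\Pp_0G)(\theta):=\EE[(G\circ\tau)(S\theta)|\Ff_0].
$$
By (i), (ii) and (iv), $\nn{\Pp_0^lG}\lesssim\nn{G}$ uniformly in~$l$. Curves in $\Hh$ are nearly flat far from the origin, so after many steps only the local part survives.

\begin{lemma}\label{lem:Contraction}
Let $1\le M\le N$ be integers and let $G$ have range $2M$. Then
$$
\nn{\Pp_0^{N-M}G-\overline G(\theta(N))}\lesssim\frac MN\nn{G}.
$$
\end{lemma}
\begin{proof}
Since $(1+N-M)^{-1}\le M/N$, Lemma~\ref{lem:Noise}(iv) lets us replace $G$ by $g=\EE[G]$. The difference is then $g\circ\Theta_1-g\circ\Theta_2$, where $(\Theta_1\theta)(t):=\theta(N-M+(t\wedge2M))$ and $\Theta_2\theta$ is the constant $\theta(N)$. Both maps are contractions of~$\Hh$. By the definition of the norm, $\|\Theta_1-\Theta_2\|\le\min\{2,CM/(1+N-M)\}\le C'M/N$. The mean value theorem gives $|g\circ\Theta_1-g\circ\Theta_2|_p\le C_p\|\Theta_1-\Theta_2\|\,|g|_{p+1}$.
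\end{proof}

We now restore the coupling. Let $c_1,c_2,\ldots$ be smooth functions, arbitrary for the moment. Given $\theta\in\Hh$, let $v(s)$, $s\in[0,1)$, be the formal series solving
\begin{equation}\label{eq:OneStep}
X(s)=\theta(s)+\eps\int_0^sk(s,s')v(s')\D s',\qquad v(s)=\sigma(X(s))\xi(s)-\sum_{r\ge1}\eps^rc_r(X(s)).
\end{equation}
After one unit of time the curve has become $S\theta+\eps\int_0^1\kappa_sv(s)\D s$. By induction on $r$, $v^{(r)}(s_0)$ is a finite sum of terms
\begin{equation}\label{eq:Picard}
\int_{[0,1)^l}F(\theta)\,\Mm\prod_{i=1}^lk(s_{\pi(i)},s_i)\,\D s_1\cdots\D s_l,\qquad 0\le\pi(i)<i.
\end{equation}
Here $\Mm$ is a monomial with times among $s_0,\ldots,s_l$, and $F$ is a product of derivatives of $\sigma,c_1,\ldots,c_r$ at the points $\theta(s_0),\ldots,\theta(s_l)$. The product of kernels is integrable, uniformly in~$s_0$.

For $s\in[0,1)^i$ put $\omega(s):=\prod_{l\le i}(1-s_l)^{H-1/2}$, an integrable weight. If $(Q_s)_{s\in[0,1)^i}$ is a family of observables with values in the $i$-linear maps on $\RR^d$, define the series
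$$
\langle Q\rangle_i:=\EE\Big[\int_{[0,1)^i}(Q_s\circ\tau)[v(s_1),\ldots,v(s_i)]\D s\,\Big|\,\Ff_0\Big],
$$
with no integral when $i=0$. By~\eqref{eq:Picard}, Lemma~\ref{lem:Noise}(ii)--(iii) and Minkowski's inequality,
\begin{equation}\label{eq:Rule}
\nn{Q_s}\lesssim a\,\omega(s)\qquad\text{implies}\qquad\nn{\langle Q\rangle_i^{(r)}}\lesssim a\quad\text{for every }r.
\end{equation}
Put $(\partial^i_sG)(\theta):=\DD^iG(S\theta)[\kappa_{s_1}\cdot,\ldots,\kappa_{s_i}\cdot]$, so that $\nn{\partial_s^iG}\lesssim\omega(s)\nn{G}$. Taylor expansion gives the transition operator and the conditional mean increment:
$$
\Pp G:=\sum_{i\ge0}\frac{\eps^i}{i!}\langle\partial^iG\rangle_i,\qquad
B:=\langle\mathrm{Id}\rangle_1=\EE\Big[\int_0^1v(s)\D s\,\Big|\,\Ff_0\Big].
$$
The term $i=0$ is $\Pp_0G$. All these operations extend to formal series of observables. The operators $\Pp$ and $\Pp_0$ increase the range by one, and $B$ has range one.

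\subsection{The corrector at all scales}\label{sec:Corrector}
Fix $h\in(H,\frac43H)$ such that $rh<1$ whenever $r$ is an integer with $rH<1$. Using $h$ in place of $H$ only serves to avoid logarithms. From now on $L$, $M$ and $N$ range over $\{1,2,4,\ldots\}$. The next proposition is the core of the paper.

\begin{proposition}\label{prop:Corrector}
There are smooth functions $c_r$, with $c_r=0$ for $r\ge1/H$, and series of observables $\Phi_N$, $R_N$ of range $2N$, such that
\begin{equation}\label{eq:Poisson}
B=(1-\Pp)\Phi_N+R_N,\qquad\nn{\Phi_N^{(r)}}\lesssim N^{rh},\qquad\nn{R_N^{(r)}}\lesssim N^{rh-1}\qquad(r\ge0).
\end{equation}
The leading coefficient is
\begin{equation}\label{eq:Phi0}
\Phi_N^{(0)}(\theta)=\int_0^{N-1}\sigma(\theta(s))\EE[\xi(s)|\Ff_0]\D s.
\end{equation}
Each implicit constant is bounded by a polynomial in the suprema over $\{|x|\le K\}$ of finitely many derivatives of~$\sigma$.
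\end{proposition}

\begin{proof}
\emph{Step 1: the recursion.} This step is algebraic and holds for any choice of the~$c_r$. Start from $\Phi_1:=0$ and $R_1:=E_1:=B$. Given $\Phi_N$ and $R_N$ satisfying the identity in~\eqref{eq:Poisson}, put
$$
g:=\EE[R_N],\qquad\psi:=\sum_{t=0}^{N-1}g\circ S^t,\qquad\Psi:=\sum_{t=0}^{N-1}\Pp_0^t(R_N-g),\qquad A:=\partial^1_0\psi.
$$
Thus $A(\theta)=\sum_{t<N}\DD g(S^{t+1}\theta)[\kappa_{-t}\,\cdot]$ is a deterministic series with values in $d\times d$ matrices. Telescoping gives
$$
R_N=(1-\Pp)(\psi+\Psi)+\Pp_0^NR_N+(\Pp-\Pp_0)(\psi+\Psi).
$$
The last term contains $\eps AB$, which is too large to be left in the remainder. But $A$ varies slowly and $B$ has already been decomposed at scale $N$, so we substitute:
$$
AB=(1-\Pp)(A\Phi_N)+\big(\Pp(A\Phi_N)-A\Pp\Phi_N\big)+AR_N.
$$
The identity in~\eqref{eq:Poisson} therefore holds at scale $2N$ with
\begin{equation}\label{eq:Flow}
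\begin{aligned}
\Phi_{2N}&:=\Phi_N+\psi+\Psi+\eps A\Phi_N,\qquad R_{2N}:=\Pp_0^NR_N+E_{2N},\\
E_{2N}&:=(\Pp-\Pp_0)\Psi+\big((\Pp-\Pp_0)\psi-\eps AB\big)+\eps\big(\Pp(A\Phi_N)-A\Pp\Phi_N\big)+\eps AR_N.
\end{aligned}
\end{equation}
These series have range $3N+1\le4N$. Iterating,
\begin{equation}\label{eq:Duhamel}
R_N=\sum_{M\le N}\Pp_0^{N-M}E_M.
\end{equation}
Every term of $E_{2N}$ carries a factor~$\eps$. By induction on $N$, the coefficients $\Phi_N^{(r)}$ and $R_N^{(r)}$ involve only $c_1,\ldots,c_r$, while for $N\ge2$ the coefficient $E_N^{(r)}$ involves only $c_1,\ldots,c_{r-1}$. The function $\overline{E}_1^{(r)}+c_r$ also involves only $c_1,\ldots,c_{r-1}$.

\emph{Step 2: order zero.} We have $B^{(0)}=\int_0^1\sigma(\theta(s))\EE[\xi(s)|\Ff_0]\D s$, which is centred. By~\eqref{eq:Flow}, $R_N^{(0)}=\Pp_0^{N-1}B^{(0)}$ and $\Phi_N^{(0)}=\sum_{t<N-1}\Pp_0^tB^{(0)}$. This is~\eqref{eq:Phi0}, and Lemma~\ref{lem:Noise}(iv) gives the bounds for $r=0$.

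\emph{Step 3: deterministic estimates.} Coefficient by coefficient, we claim that
\begin{equation}\label{eq:Det}
\begin{gathered}
|A|\lesssim N^{H+1/2}|g|,\qquad|\partial^1_s\psi-A|\lesssim\omega(s)|g|,\qquad|A\circ S-A|\lesssim|g|,\\
|\partial^i_s\psi|\lesssim\omega(s)N^{2H}|g|\quad(i\ge2),\qquad|\partial^i_sA|\lesssim\omega(s)N^{2H}|g|\quad(i\ge1).
\end{gathered}
\end{equation}
For $s\in[0,1)$ and $t\ge0$ we have $1+t-s\ge(1+t)(1-s)$, so~\eqref{eq:Kernel} gives $\|\kappa_{s-t}\|\le C\omega(s)(1+t)^{H-1/2}$. Summing over $t<N$ proves the first bound. In the last two bounds the $t$-th summand contains at least two such factors, and $\sum_{t<N}(1+t)^{2H-1}\le CN^{2H}$. The second bound follows from $\sum_{t\ge0}\|\kappa_{s-t}-\kappa_{-t}\|\le C\omega(s)$. For the third, a shift of the summation index gives
$$
A(S\theta)-A(\theta)=\DD g(S^{N+1}\theta)[\kappa_{1-N}\,\cdot]-\DD g(S\theta)[\kappa_0\,\cdot]+\sum_{t=1}^{N-1}\DD g(S^{t+1}\theta)[(\kappa_{1-t}-\kappa_{-t})\,\cdot],
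$$
and $\sum_{t\ge1}\|\kappa_{1-t}-\kappa_{-t}\|<\infty$ because $H<\frac12$.

\emph{Step 4: the new error at order $r$.} Write $G=O_r(a)$ if $\nn{G^{(j)}}\lesssim aN^{jh}$ for all $j\le r$. These bounds multiply when one factor is deterministic, and $\eps^iO_{r-1}(a)=O_r(aN^{-ih})$ for $i\ge1$. Let $r\ge1$, and suppose $c_1,\ldots,c_{r-1}$ have been chosen so that $\Phi_N=O_{r-1}(1)$ and $R_N=O_{r-1}(1/N)$, uniformly in~$N$. Then $g=O_{r-1}(1/N)$, and $\Psi=O_{r-1}(1/N)$ by Lemma~\ref{lem:Noise}(iv). We estimate the four terms of $E_{2N}$ using~\eqref{eq:Rule} and~\eqref{eq:Det}. The first two are
\begin{align*}
(\Pp-\Pp_0)\Psi&=\eps\,O_{r-1}(N^{-1}),\\
(\Pp-\Pp_0)\psi-\eps AB&=\eps\langle\partial^1\psi-A\rangle_1+\sum_{i\ge2}\frac{\eps^i}{i!}\langle\partial^i\psi\rangle_i
=\eps\,O_{r-1}(N^{-1})+\eps^2O_{r-1}(N^{2H-1}).
\end{align*}
For the third, Leibniz's rule writes $\partial^i(A\Phi_N)-A\,\partial^i\Phi_N$ as $(A\circ S-A)\partial^i\Phi_N$ plus products $(\partial^jA)(\partial^{i-j}\Phi_N)$ with $1\le j\le i$. Hence
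$$
\eps\big(\Pp(A\Phi_N)-A\Pp\Phi_N\big)=\sum_{i\ge0}\frac{\eps^{i+1}}{i!}\big\langle\partial^i(A\Phi_N)-A\,\partial^i\Phi_N\big\rangle_i
=\eps\,O_{r-1}(N^{-1})+\eps^2O_{r-1}(N^{2H-1}).
$$
The fourth is $\eps AR_N=\eps\,O_{r-1}(N^{H-3/2})$. Since $h>H$, all four are $O_r(1/N)$. Thus
\begin{equation}\label{eq:E}
\nn{E_M^{(r)}}\lesssim M^{rh-1}
\end{equation}
for all $M\ge2$, whatever the choice of~$c_r$.

\emph{Step 5: the choice of $c_r$.} Suppose $rH<1$. By~\eqref{eq:E}, the series $\sum_{M\ge2}\overline{E}_M^{(r)}$ converges with all its derivatives on $\{|x|\le K\}$. Its terms do not depend on $K$ or on $c_r$. By the end of Step~1, there is thus a unique smooth $c_r$ on $\RR^d$ such that
$$
\sum_{M\ge1}\overline{E}_M^{(r)}=0.
$$
If $rH\ge1$, so that $rh>1$, take $c_r:=0$. Now~\eqref{eq:E} also holds for $M=1$. In both cases $|\sum_{M\le N}\overline{E}_M^{(r)}|\lesssim N^{rh-1}$: in the first case we sum~\eqref{eq:E} over $M>N$, and in the second over $M\le N$. By~\eqref{eq:Duhamel} and Lemma~\ref{lem:Contraction},
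$$
\nn{R_N^{(r)}}\lesssim N^{rh-1}+\sum_{M\le N}\frac MN\,M^{rh-1}\lesssim N^{rh-1}.
$$
It follows that $\psi+\Psi=O_r(1)$, and $\eps A\Phi_N=O_r(1)$ by~\eqref{eq:Det}. Summing the first relation of~\eqref{eq:Flow} gives $\nn{\Phi_N^{(r)}}\lesssim\sum_{M<N}M^{rh}\lesssim N^{rh}$, which completes the induction.

Each constant was obtained from finitely many earlier ones, and from bounds on derivatives of $\sigma$ on $\{|x|\le K\}$, by sums and products. This proves the last assertion.
\end{proof}

\subsection{Identification of the counterterms and proof of Proposition~\ref{prop:Counter}}
Uniqueness is immediate by induction on~$r$. We show that the functions $c_r$ of Proposition~\ref{prop:Corrector} satisfy~\eqref{eq:Centring}. Let $u$ solve~\eqref{eq:Formal}, and take $K>|x|$ and $T\le L<2T$. Put $\theta_j:=x+\eps\int_0^jk(j+\cdot,s)u(s)\D s$. For a series of observables $G$, let $G[j]$ be the formal expansion of $(G\circ\tau^j)(\theta_j)$ around the constant curve~$x$.

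On $[j,j+1)$, $u$ is the solution of~\eqref{eq:OneStep} with shifted noise, evaluated at~$\theta_j$. Hence $\EE[U_{j+1}|\Ff_j]=B[j]$ and $\EE[G[j+1]|\Ff_j]=(\Pp G)[j]$. By~\eqref{eq:Poisson},
\begin{equation}\label{eq:FormalDec}
U_{j+1}=\Delta_{j+1}+\Phi_L[j]-\Phi_L[j+1]+R_L[j],
\end{equation}
where the coefficients of $\Delta_{j+1}$ are martingale differences.

We claim that $\|\theta_j^{(i)}\|$ is $O(L^{ih})$ in every $L^p(\Omega)$, uniformly in $j\le L$. This is clear for $i=0$; assume it for $i\le r$. By~\eqref{eq:Poisson}, \eqref{eq:Picard} and H\"older's inequality, the $r$-th coefficients of $\Phi_L[j]$ and $L\,R_L[j]$, and the variable $\sup_{[j,j+1)}|u^{(r)}|$, are $O(L^{rh})$ in every $L^p(\Omega)$. So is $\Delta^{(r)}_{j+1}$ for $j<L$. Burkholder's inequality and~\eqref{eq:FormalDec} give
$$
\|U^{(r)}_{j-l+1}+\cdots+U^{(r)}_j\|_p\le CL^{rh}(l\wedge L)^{1/2},\qquad j\le L.
$$
As $\sum_ll^{H-3/2}(l\wedge L)^{1/2}\le CL^H$, Lemma~\ref{lem:Abel} proves the claim for $i=r+1$. Summing~\eqref{eq:FormalDec} and taking expectations now yields $|\int_0^T\EE[u^{(r)}(t)]\D t|\le CT^{rh}$, which implies~\eqref{eq:Centring}.

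Finally, by induction on $r$, $c_r(x)+T^{-1}\int_0^T\EE[u^{(r)}(t)]\D t$ is a homogeneous polynomial of degree $r+1$ in $\sigma(x),\ldots,\DD^r\sigma(x)$. These polynomials converge for all values of their arguments, so their limit $c_r(x)$ has the same form.\qed

\subsection{Martingale decomposition of the scheme}\label{sec:Decomp}
To prove both theorems together we let the noise have a variable strength. Let $\nu_n\to\nu\in\{0,1\}$ with $\nu_n\ge n^{-1/2}$. Here and in Section~\ref{sec:Tight}, $\eps$ is a number:
$$
\eps:=\nu_nn^{-H},\qquad\eta:=\frac1{\nu_n\sqrt n}\in[n^{-1/2}/C,\,1].
$$
Extend $y$ by a constant beyond time one, and consider
\begin{equation}\label{eq:Micro}
\begin{gathered}
X(t)=y_n(t/n)+\eps\int_0^tk(t,s)u(s)\D s,\qquad u=\sigma_n(X)\xi-\sum_{1\le r<1/H}\eps^rc_r[\sigma_n](X)+\eta\,b_n(X),\\
Y_n(t):=X(nt),\qquad Z_n(t):=\frac{\nu_n}{\sqrt n}\int_0^{nt}u(s)\D s.
\end{gathered}
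\end{equation}
By Proposition~\ref{prop:Counter}, $c_r[\sigma_n]$ and its derivatives are locally at most $n^{o(1)}$. For $rH>\frac12$ the ratio $\eps^r/\eta$ decays like a power of $n$, so these counterterms can be cancelled by changing $b_n$ without changing its limit. Hence~\eqref{eq:Scheme} is a case of~\eqref{eq:Micro} with $\nu_n=1$.

In the rest of this subsection, $b_n$ and $\sigma_n$ are supported in a fixed ball. Then $|u|\le C(1+|\xi|)$ for large $n$, and there is no explosion. We write $\Oo(a)$ for a random variable whose $L^p(\Omega)$ norm is at most $n^{o(1)}a$ for every $p$, uniformly in $j\le n$. Since $p$ is arbitrary, the maximum over $j\le n$ of such variables is again~$\Oo(a)$. The forward curves
$$
\theta_j:=y_n((j+\cdot)/n)+\eps\int_0^jk(j+\cdot,s)u(s)\D s
$$
are $\Ff_j$-measurable and satisfy $\theta_j(0)=X(j)$ and $\theta_{j}=S\theta_{j-1}+\eps\int_0^1\kappa_su(j-1+s)\D s$. The assumption on $y'$ gives $\|\theta_0\|\le C$. Together with the summability of the second line of~\eqref{eq:Kernel}, it also gives
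\begin{equation}\label{eq:Osc}
\sup_{|t-t'|\le1}|\theta_j(t)-\theta_j(t')|=\Oo(n^{-H}).
\end{equation}

Take $L\in[n^{3/4},2n^{3/4})$. As $h<\frac43H$, the number $\lambda:=\eps L^h$ is bounded by a negative power of~$n$ for large $n$. Fix $q$ such that $\lambda^{q+1}\le1/n$ for large~$n$. With $\Phi_L$ built from $\sigma_n$, define
\begin{align*}
\varphi_j&:=\one_{\{\|\theta_j\|\le K\}}\sum_{r\le q}\eps^r(\Phi_L^{(r)}\circ\tau^j)(\theta_j),\\
e_j&:=\one_{\{\|\theta_{j-1}\|\le K-1\}}\Big(\int_{j-1}^j\big(u-\eta b_n(X)\big)(s)\D s-\sigma_n(X(j-1))m_j+\varphi_j-\varphi_{j-1}\Big).
\end{align*}

\begin{proposition}\label{prop:Decomp}
There is $\delta>0$ such that $\varphi_j=\Oo(1)$, $e_j=\Oo(n^{-\delta})$ and $\EE[e_j|\Ff_{j-1}]=\Oo(\eta n^{-\delta})$.
\end{proposition}
\begin{proof}
The constants of Proposition~\ref{prop:Corrector} are now at most $n^{o(1)}$, so $\eps^r|\Phi_L^{(r)}|_p=\Oo(\lambda^r)$ and $\varphi_j=\Oo(1)$. From here on we work on the event $\{\|\theta_{j-1}\|\le K-1\}\in\Ff_{j-1}$.

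Let $v^{(r)}$ be the coefficients in~\eqref{eq:OneStep}, with $\theta=\theta_{j-1}$ and noise $\xi(j-1+\cdot)$. For each $i\ge0$,
\begin{equation}\label{eq:TaylorU}
\sup_{0\le s<1}\Big|\big(u-\eta b_n(X)\big)(j-1+s)-\sum_{r\le i}\eps^rv^{(r)}(s)\Big|=\Oo(\eps^{i+1}+\eps\eta).
\end{equation}
Indeed $X(j-1+s)-\theta_{j-1}(s)=\eps\int_0^sk(s,s')u(j-1+s')\D s'$ is $\Oo(\eps)$, which settles $i=0$. If~\eqref{eq:TaylorU} holds for $i$, this displacement agrees with its formal expansion to order $i+1$, up to $\Oo(\eps^{i+2}+\eps\eta)$. Taylor's formula for $\sigma_n$ and the $c_r[\sigma_n]$ then gives the case $i+1$.

For $\|\theta\|\le K-1$ and any $\zeta\in\Hh$,
$$
\Big|G(\theta+\zeta)\one_{\{\|\theta+\zeta\|\le K\}}-\sum_{i\le l}\frac1{i!}\DD^iG(\theta)[\zeta,\ldots,\zeta]\Big|\le C_l|G|_{l+1}\|\zeta\|^{l+1}.
$$
This is Taylor's formula if $\|\zeta\|\le1$, and is trivial otherwise. Apply it to $G=\eps^r\Phi_L^{(r)}\circ\tau^j$ with $l=q-r$, $\theta=S\theta_{j-1}$ and $\zeta=\theta_j-S\theta_{j-1}$, whose norm is $\Oo(\eps)$. Then expand $\zeta$ by~\eqref{eq:TaylorU}. The terms of total order at most $q$ are those of the formal series defining $\Pp\Phi_L$, before conditioning. Every other term is $\Oo(\lambda^r\eps^{q-r+1})$ or $\Oo(\lambda^r\eps\eta)$. Since $\eps\le\lambda\le1$, conditioning on $\Ff_{j-1}$ gives
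$$
\EE[e_j|\Ff_{j-1}]=\sum_{r\le q}\eps^r\big((B+\Pp\Phi_L-\Phi_L)^{(r)}\circ\tau^{j-1}\big)(\theta_{j-1})+\Oo(\lambda^{q+1}+\eps\eta).
$$
By~\eqref{eq:Poisson}, $B+\Pp\Phi_L-\Phi_L=R_L$ and the sum is $\Oo(1/L)$. The total is $\Oo(\eta(n^{-1/4}+n^{-H}))$.

It remains to bound $e_j$ itself. The probability that $\|\theta_j-S\theta_{j-1}\|>1$ is smaller than any power of $n$, so the indicator in $\varphi_j$ is harmless. For $i\in\{j-1,j\}$, \eqref{eq:Osc} gives $\theta_i(s)-X(j-1)=\Oo((1+s)n^{-H})$. By~\eqref{eq:Phi0} and Assumption~\ref{assu:Noise},
$$
\varphi_i=\sigma_n(X(j-1))\chi_i+\Oo(\lambda+n^{-H}+L^{-1}).
$$
The integral in $e_j$ equals $\sigma_n(X(j-1))\int_{j-1}^j\xi(s)\D s+\Oo(n^{-H})$. The leading terms cancel by the definition~\eqref{eq:Gordin} of~$m_j$.
\end{proof}

\subsection{Tightness and proofs of Theorems~\ref{thm:Main} and~\ref{thm:Class}}\label{sec:Tight}
We drop the support condition on $b_n$ and~$\sigma_n$.

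\begin{proposition}\label{prop:Limit}
Let Assumptions~\ref{assu:Model} and~\ref{assu:Noise} hold. For~\eqref{eq:Micro}, the probability of explosion before time $n$ tends to zero, and $(Y_n,Z_n,W_n)$ is tight in $\Dd(\TT)\times\Cc^\gamma(\TT)\times\Dd(\TT)$ for all $\gamma<\frac12$. Every limit point solves~\eqref{eq:System} with $\nu\sigma$ in place of~$\sigma$.
\end{proposition}
\begin{proof}
Let $Z_n'$ be the sum of $\int_0^\cdot b_n(Y_n(s))\D s$ and the linear interpolation of the values $\nu_nn^{-1/2}\sum_{i\le j}\sigma_n(X(i-1))m_i$ at the times~$j/n$. We shall prove that, for every $\gamma\in(\frac12-H,\frac12)$,
\begin{equation}\label{eq:Goal}
[Z_n]_\gamma\text{ is tight,}\qquad\|Z_n-Z_n'\|_\infty+\|Y_n-y-\Gg Z_n\|_\infty\longrightarrow0\text{ in probability.}
\end{equation}
In Steps 1 and 2 the coefficients are supported in a fixed ball.

\emph{Step 1: the process $Z_n$.} By Burkholder's inequality and Kolmogorov's criterion, $[Z_n']_\gamma$ is bounded in every $L^p(\Omega)$. Note that $Z_n'$ does not involve~$K$. Let $Q_n$ be the linear interpolation of $\nu_nn^{-1/2}(\sum_{i\le j}e_i+\varphi_0-\varphi_j)$. By Proposition~\ref{prop:Decomp} and Burkholder's inequality, for grid points $s<t$,
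$$
\|Q_n(t)-Q_n(s)\|_p\le n^{o(1)}\big(n^{-\delta}(t-s)^{1/2}+n^{-\delta}(t-s)+n^{-1/2}\big).
$$
This is $o(1)(t-s)^{\gamma'}$ for every $\gamma'<\frac12$, so $[Q_n]_\gamma\to0$ in probability.

Let $J$ be the first $j$ with $\|\theta_j\|>K-1$, capped at~$n$. On $[0,J/n]$ the function $Z_n-Z_n'-Q_n$ vanishes at grid points, and the supremum of its derivative is $\Oo(\sqrt n)$. Its $\gamma$-seminorm there is thus $\Oo(n^{\gamma-1/2})$. Hence $[Z_n-Z_n']_{\gamma,[0,J/n]}\to0$ in probability, for each~$K$. On the other hand, Lemma~\ref{lem:Abel} gives, for $j\le n$,
\begin{align*}
\|\theta_j\|&\le C+C\eps\max_{i\le n}u_i^*+C[Z_n]_{\gamma,[0,j/n]}\;n^{1/2-H}\sum_{l\ge1}l^{H-3/2}\Big(\frac{l\wedge n}n\Big)^\gamma\\
&\le C\big(1+[Z_n]_{\gamma,[0,j/n]}\big)+\Oo(\eps),
\end{align*}
with $C$ independent of~$K$. Taking $j=J$ shows that $\limsup_n\PP(J<n)\to0$ as $K\uparrow\infty$. Therefore $[Z_n-Z_n']_\gamma\to0$ in probability.

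\emph{Step 2: the process $Y_n$.} Write $nt=j+s$ with $s\in[0,1)$. Since $X(j+s)-\theta_j(s)$ is bounded by $C\eps u^*_{j+1}$, Lemma~\ref{lem:Abel} yields, uniformly in $t\in\TT$,
$$
Y_n(t)=y_n(t)+\int_0^\infty\big(Z_n(j/n)-Z_n((j/n-x)^+)\big)\mu_{n,s}(\D x)+\Oo(\eps).
$$
Here $\mu_{n,s}$ gives mass $n^{1/2-H}(\kappa_{1-l}(s)-\kappa_{-l}(s))$ to the point $l/n$, for $l\ge1$. This mass is at most $Cn^{-1}(l/n)^{H-3/2}$ in absolute value. Moreover $\mu_{n,s}((x,\infty))=n^{1/2-H}\kappa_{-\fl{nx}}(s)\to x^{H-1/2}$ for $x>0$, uniformly in~$s$. For $[z]_\gamma\le1$, the functions $x\mapsto z(t)-z((t-x)^+)$ are equicontinuous, bounded by $x^\gamma$ and constant on $[1,\infty)$. Their $\mu_{n,s}$-integrals therefore converge to~\eqref{eq:G}, uniformly in $z$, $t$ and~$s$. The functions $\Gg z$ are equicontinuous too, and~\eqref{eq:Goal} follows.

\emph{Step 3: identification.} Whenever~\eqref{eq:Goal} holds, $(Y_n,Z_n,W_n)$ is tight, and every limit point $(Y,Z,W)$ is continuous with $Y=y+\Gg Z$. The $W_n$ are $(\Ff_{\fl{nt}})$-martingales bounded in $L^2(\Omega)$, and $(Y_n,Z_n)(\fl{nt}/n)$ is adapted. Hence $W$ is a martingale, and so a Brownian motion, in the filtration of $(Y,Z,W)$. As in~\cite{HJMS,RTY23}, we now use~\cite[Theorem~2.2]{KP91}: if adapted c\`adl\`ag integrands and $L^2$-bounded martingales converge jointly in the Skorokhod topology, then the stochastic integrals of their left limits converge jointly with them. With the integrands $\nu_n\sigma_n(Y_n(\fl{nt}/n))$, this shows that $Z_n'$ converges to $\int b(Y)\D s+\nu\int\sigma(Y)\D W$, which must equal~$Z$.

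\emph{Step 4: general coefficients.} Let $\beta$ be smooth and compactly supported, with $0\le\beta\le1$ and $\beta=1$ on $\{|x|\le K'+1\}$. Let $Y_n^\beta$ be the scheme built from $(\beta b_n,\beta\sigma_n)$. The counterterms are local, by Proposition~\ref{prop:Counter}. So on $\{\|Y^\beta_n\|_\infty<K'\}$ the original scheme does not explode and coincides with the truncated one. By Steps 1--3, the limit points of $Y_n^\beta$ solve~\eqref{eq:System} with coefficients $(\beta b,\nu\beta\sigma)$.

For all such solutions, $\|Y\|_\infty$ is bounded in probability, uniformly in~$\beta$. Indeed, linear growth, the Burkholder--Davis--Gundy inequality and the fractional Gronwall lemma bound all moments of the coordinates $Y^I_t$, uniformly in $t$. By Kolmogorov's criterion, $[Z^I]_\gamma$ and hence $\|Y^I\|_\infty$ are bounded in probability. All the coefficients are bounded until $Y^I$ leaves a ball, so stopping gives the same for $[Z]_\gamma$ and $\|Y\|_\infty$. Thus $\limsup_n\PP(\|Y_n^\beta\|_\infty\ge K')\to0$ as $K'\uparrow\infty$. So~\eqref{eq:Goal} holds for the original scheme, and Step~3 applies to it.
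\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Apply Proposition~\ref{prop:Limit} with $\nu_n=1$, and use uniqueness in law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Class}]
Let $T_\eps$ be the time scale in the statement, and put $n:=\lceil T_\eps\rceil$ and $\nu_n:=\eps n^H$. It suffices to argue along sequences $\eps\downarrow0$ for which $n$ is strictly increasing. Set $a_i:=0$ for $i>1/(2H)$. Then $X^\eps$ solves~\eqref{eq:Micro} with
$$
b_n=\sum_{1\le i<1/H}\eps^{i+1}n^{H+1/2}(c_i-a_i).
$$
In case (i), $\nu_n\to1$ and $\eps^{i+1}n^{H+1/2}\sim n^{1/2-iH}$, so $b_n$ converges to the stated drift. In case (ii), $\eps^{r+1}n^{H+1/2}\to1$, so $b_n\to c_r-a_r$. Moreover $\nu_n\sim\eps^{(1/2-rH)/(H+1/2)}\to0$ and $\nu_n\sqrt n\sim\eps^{-r}\to\infty$. In both cases the limiting coefficients are Lipschitz, so the limit equation has a unique solution. Proposition~\ref{prop:Limit} gives the convergence, since $T_\eps/n\to1$.

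If $a_r(x)\ne c_r(x)$, the limit in (ii) is not constant. As $T_\eps=o(\eps^{-1/H})$, the process $X^\eps(\eps^{-1/H}\cdot)$ then moves a fixed distance from $x$ within a time that tends to zero. This rules out tightness in $\Dd(\TT)$.
\end{proof}

\section{Applications}\label{sec:Appl}

\subsection{Wong--Zakai approximations for every Hurst parameter}
Let $W$ be a two-sided standard Brownian motion. Let $W^{n}$ be either its linear interpolation on the grid of mesh $1/n$, or its convolution with $n\varrho(n\,\cdot)$, where $\varrho$ is smooth, compactly supported and of integral one. In both cases $\dot W^n(t)=\sqrt n\,\xi(nt)$ for a centred Gaussian noise $\xi$ with finite range of dependence, whose law does not depend on~$n$.

\begin{corollary}\label{cor:WZ}
Let Assumption~\ref{assu:Model} hold with $b$ locally Lipschitz and $\sigma$ smooth. For every $H\in(0,\frac12)$, the solution of
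$$
Y_n(t)=y(t)+\int_0^t(t-s)^{H-1/2}\Big(b(Y_n)+\sigma(Y_n)\dot W^n-\sum_{\substack{r\le1/(2H)\\r\textup{ odd}}}n^{1/2-rH}c_r(Y_n)\Big)(s)\,\D s
$$
converges uniformly on $\TT$, in probability, to the It\^o solution $Y$ driven by~$W$. The same holds for $Z_n$ and~$Z$.
\end{corollary}
\begin{proof}
Suppose $c_i=0$ for all even $i<r$. Replacing $(\eps,\xi)$ by $(-\eps,-\xi)$ in~\eqref{eq:Formal} shows that $u^{(r)}+c_r$ is multiplied by $(-1)^{r+1}$ when $\xi$ changes sign. As $-\xi$ has the law of $\xi$, \eqref{eq:Centring} gives $c_r=0$ if $r$ is even. So the equation is~\eqref{eq:Scheme}, in case~(C).

The process $W_n$ of~\eqref{eq:Gordin} converges to $W$ uniformly in probability. By Proposition~\ref{prop:Limit}, every limit point of $(Y_n,Z_n,W)$ therefore solves~\eqref{eq:System}. The coefficients are locally Lipschitz, so Picard iteration and localisation show that every solution satisfies $(Y,Z)=F(W)$ for one measurable map~$F$. Thus $(Y_n,Z_n,W)$ converges weakly to $(F(W),W)$. Approximating $F(W)$ in probability by continuous functions of $W$ turns this into convergence in probability.
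\end{proof}

For $H>\frac16$ only $c_1$ appears. For the linear interpolation, \eqref{eq:c1} gives
$$
c_1=\frac{1}{(H+\frac12)(H+\frac32)}\sum_a(\DD\sigma_a)\sigma_a.
$$
Up to the normalisation of the kernel, the constant is the mean of the periodic counterterm found in~\cite{BFGMS}.

\subsection{The rough Bergomi model with dependent innovations}
Consider Example~\ref{ex:Bergomi} in discrete time, with smooth~$f$. The counterterms are then weighted sums of joint cumulants,
$$
\Kk_r:=\sum_{i_1,\ldots,i_r\ge1}w_{i_1}\cdots w_{i_r}\,\mathrm{cum}(\xi^2_0,\xi^1_{-i_1},\ldots,\xi^1_{-i_r}).
$$
Splitting a cumulant at the largest gap between its times and using Assumption~\ref{assu:Noise} shows that it decays faster than any power of $\max_li_l$. In particular the series converges. Let $P_n$ be the log-price given by the plain rough Donsker scheme of~\cite{HJMS}, that is, the second coordinate of $Z_n$ in~\eqref{eq:Scheme} when the counterterms are left out.

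\begin{corollary}\label{cor:Bergomi}
We have $c_r(x)=(0,\Kk_r\DD^rf(x^1)/r!)$. In the rough Bergomi model, $P_n$ converges weakly to the log-price if and only if $\Kk_r=0$ for all $1\le r\le1/(2H)$. If $\Kk_r$ is the first nonzero term and $rH<\frac12$, then $n^{rH-1/2}P_n$ converges weakly to $\frac{\Kk_r}{r!}\int_0^\cdot\DD^rf(Y^1_s)\D s$.
\end{corollary}
\begin{proof}
With the stated $c_r$, the solution of~\eqref{eq:Formal} satisfies $X^1=x^1+\eps G_j$ on $[j-1,j)$, where $G_j:=\sum_{i=1}^{j-1}w_i\xi^1_{j-i}$. The relation between moments and cumulants gives the formal identity
$$
\EE[\xi^2_jf(x^1+\eps G_j)]=\sum_{r\ge1}\frac{\eps^r}{r!}\,\mathrm{cum}(\xi_j^2,\underbrace{G_j,\ldots,G_j}_{r})\,\EE[\DD^rf(x^1+\eps G_j)].
$$
The cumulants converge to $\Kk_r$ faster than any power of $j$, while the moments of $G_j$ grow at most polynomially. Hence~\eqref{eq:Centring} holds, which identifies~$c_r$. The price does not feed back into the volatility, so
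$$
P_n=Z_n^2+\sum_{1\le r\le1/(2H)}n^{1/2-rH}\frac{\Kk_r}{r!}\int_0^\cdot\DD^rf(Y_n^1(s))\D s.
$$
Theorem~\ref{thm:Main} gives the stated limits. In the rough Bergomi model $\DD^rf=(a/2)^rf>0$. A first nonzero $\Kk_r$ therefore makes $P_n$ diverge if $rH<\frac12$, and changes the mean of its limit if $rH=\frac12$.
\end{proof}

\subsection{How much independence does the rough Donsker scheme need?}
A sequence is \emph{$\ell$-wise independent} if any $\ell$ of its terms are independent. Under Assumption~\ref{assu:Noise}, pairwise independence is enough for the random walk to have the same Brownian limit as in the iid case. For rough volatility the requirement grows as $H$ decreases.

\begin{corollary}\label{cor:Wise}
Consider case \textup{(D)} with $w_i>0$ for $i\ge1$, under Assumptions~\ref{assu:Model} and~\ref{assu:Noise}.
\begin{enumerate}[\upshape(i)]
\item If the $\xi_j$ are martingale differences, or are $\ell$-wise independent with $\ell H>\frac12$, then Theorem~\ref{thm:Main} holds without counterterms.
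\item Let $\ell\ge2$, $\ell H\le\frac12$ and $\rho\ne0$. There is a bounded, stationary, $\ell$-wise independent sequence, centred, with covariance $\Gamma$ and finite range of dependence, for which $P_n$ does not converge to the rough Bergomi log-price.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Suppose $c_1=\cdots=c_{r-1}=0$. On $[j-1,j)$, $u^{(r)}+c_r$ is then a combination of monomials of degree $r+1$, each with exactly one factor from $\xi_j$ and the others from earlier times. These are centred for martingale differences, and also under $\ell$-wise independence if $r<\ell$. Hence $c_r=0$ for all $r\le1/(2H)$.

(ii) Let $(\alpha_j)$, $(\alpha'_j)$ and $(\beta_j)$ be independent sequences of independent fair signs. Call $\{j-\ell,\ldots,j\}$ a \emph{block} if $\beta_j=1$ and $\beta_{j-1}=\cdots=\beta_{j-\ell}=-1$. Distinct blocks are disjoint. Put $\xi^1_j:=\alpha_{j-1}\cdots\alpha_{j-\ell}$ if a block ends at $j$, and $\xi_j^1:=\alpha_j$ otherwise. Finally put $\xi^2_j:=\rho\xi_j^1+\sqrt{1-\rho^2}\,\alpha_j'$.

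Given $(\beta_j)$, the signs $\xi^1$ in a block are uniform subject to having product one, and different blocks and the remaining sites are independent. Hence any $\ell$ of them are independent fair signs. The joint moments of order at most $\ell$ are those of an iid sequence, so $\Kk_r=0$ for $r<\ell$. For the same reason the cumulant in $\Kk_\ell$ equals the moment $\EE[\xi_0^2\xi^1_{-i_1}\cdots\xi^1_{-i_\ell}]$. This is $\rho\,2^{-\ell-1}$ if $(i_1,\ldots,i_\ell)$ is a permutation of $(1,\ldots,\ell)$, and zero otherwise. Thus $\Kk_\ell=\rho\,2^{-\ell-1}\ell!\,w_1\cdots w_\ell\ne0$, and Corollary~\ref{cor:Bergomi} applies.
\end{proof}

At $H=0.1$, for example, six-wise independence suffices and five-wise independence does not. Together with~\eqref{eq:c1}, the construction also shows that none of the $\fl{1/(2H)}$ counterterms can be dropped from Theorem~\ref{thm:Main}.

\appendix
\section{Proof of Lemma~\ref{lem:Noise}}\label{app:Noise}
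Let $\Mm'$, $j$ and $t$ be as in the definition of $\nn{\cdot}_p$.

(i) For deterministic $g$, the quantity to be bounded is $(1+t)^p|g|_p\|\EE[\Mm'|\Ff_{-j-t}]-\EE[\Mm']\|_p$. It is at most $C_p|g|_p$, by stationarity and Assumption~\ref{assu:Noise}.

(ii) The operation $\Lambda$ commutes with conditional expectations and with multiplication by~$\Mm'$. We apply the deterministic bound pathwise, inside both $L^p(\Omega)$ norms.

(iii) Let $G':=\EE[\Mm(G\circ\tau)|\Ff_0]$. The first term of $\nn{G'}_p$ is bounded by the inequalities of Jensen and H\"older. Since $\Mm'$ is $\Ff_0$-measurable,
$$
\EE[\Mm'G'|\Ff_{-j-t}]=\EE\big[((\Mm'\Mm)\circ\tau^{-1})\,G\,\big|\,\Ff_{-j-1-t}\big]\circ\tau.
$$
The monomial $(\Mm'\Mm)\circ\tau^{-1}$ has times in $[-j-1,0)$. So the second term of $\nn{G'}_p$ is at most $\nn{G}_{p+\deg\Mm}$.

(iv) By (i) we may assume $\EE[G]=0$. Put $G_l:=\EE[G\circ\tau^l|\Ff_0]$ and $p':=2p+4$. The definition of $\nn{G}_{p'}$, with the empty monomial, gives $\||G_l|_p\|_{2p}\le(1+l)^{-p'}\nn{G}_{p'}$. This bounds the first term of $\nn{G_l}_p$. For the second, let
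$$
a:=\Big\|\,\big|\EE[\Mm'G_l|\Ff_{-j-t}]-\EE[\Mm'G_l]\big|_p\Big\|_p.
$$
H\"older's inequality gives $a\le C(1+l)^{-p'}\nn{G}_{p'}$. Shifting by $\tau^{-l}$ as in (iii) gives $a\le(1+t)^{-p'}\nn{G}_{p'}$. The geometric mean of these two bounds is at most $C(1+l)^{-2}(1+t)^{-p}\nn{G}_{p'}$, as required.\qed

\end{document}
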